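\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rek}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\FD}{\mathcal{F}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\sym}{{\rm sym}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\St}{{\rm St}}
\newcommand{\Wr}{{\rm Wr}}
\newcommand{\ad}{{\rm ad}}
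\newcommand{\wt}{\,\widehat{\otimes}\,}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Central Zeros in a $\GL(6)$ Family]{Central Zeros in a $\GL(6)$ Family of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Due\~nez and Miller gave evidence that twisting the family $\{\sym^2f:f\in H_k\}$ by a fixed $\GL(2)$ form produces orthogonal symmetry; here $H_k$ is the Hecke basis of cusp forms of weight $k$ and level one. When the signs are even, the Katz--Sarnak conjecture then predicts that almost none of these $L$-functions vanish at the central point. We prove this unconditionally when the fixed form is an elliptic curve $E$ of root number $-1$ with split multiplicative reduction at $2$, $3$ or $5$, under a mild condition on the conductor. In fact the number of $f\in H_k$ with $L(\frac12,E\times\sym^2f)=0$ is bounded independently of $k$. A larger split prime $p$ gives a positive proportion of non-zero values. For companion families with odd sign we show that all but boundedly many Selmer groups have dimension one. No moments are computed. The main point is that central vanishing is a Zariski closed condition on the $p$-adic Hecke algebra.
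\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Katz and Sarnak \cite{KS} attach to a family of $L$-functions a classical compact group, whose eigenvalues near $1$ should model the zeros near $s=\frac12$. The most arithmetic consequence concerns the central point itself. In an SO(even) family almost no member should vanish there, and in an SO(odd) family almost every member should vanish to order one. Under GRH the $1$-level density gives partial results of this kind \cite{ILS}. To reach density one in this way requires test functions of unbounded Fourier support.

Let $H_k$ be the set of normalized cuspidal Hecke eigenforms of even weight $k$ for $\SL_2(\Z)$, so that $|H_k|=\frac k{12}+O(1)$. Due\~nez and Miller \cite{DM} studied the $\GL(6)$ family $\{\phi\times\sym^2f:f\in H_k\}$ for a fixed even Maass form $\phi$. All of its signs are even, and its $1$- and $2$-level densities agree with SO(even) for small support. That support is too small to show that any central value is non-zero.

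We take the fixed form to be a newform $g$ of weight $2$, level $N$ and trivial character, and put
\[
\FD_{g\times\sym^2H_k}\ =\ \{g\times\sym^2f:\ f\in H_k\}.
\]
The conductor still has size $k^4$, and the Satake parameters have the same second moment as in \cite{DM}. Every member has sign $-\varepsilon(g)$, where $\varepsilon(g)$ is the sign of $g$ (Appendix \ref{sec:app}). So the expected symmetry is SO(even) if $\varepsilon(g)=-1$ and SO(odd) if $\varepsilon(g)=1$. In the even case we assume
\begin{equation}\label{eq:H}
\varepsilon(g)=-1,\qquad a_g(p)=1\ \text{ for a prime } p\mid N,\qquad N/p\ \text{ is not a square}.
\end{equation}
For an elliptic curve the middle condition means split multiplicative reduction at $p$. Our main result is

\begin{thm}\label{thm:main}
Assume \eqref{eq:H}. There is a rational number $\theta$ with $0<\theta\le1$ such that
\[
\#\{f\in H_k:\ L(\tfrac12,g\times\sym^2f)\ne0\}\ =\ \theta\,|H_k|+O_g(1).
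\]
If $p\le5$ then $\theta=1$: the number of $f\in H_k$ with $L(\frac12,g\times\sym^2f)=0$ is bounded independently of $k$.
\end{thm}

Behind this lies a rigidity property of the central zeros. Fix an isomorphism $\overline\Q_p\cong\C$, and call $f$ \emph{ordinary} if $a_f(p)$ is a $p$-adic unit. Each $H_k$ contains only $O_p(1)$ ordinary forms \cite{Hi}.

\begin{thm}\label{thm:rigid}
Assume \eqref{eq:H}, and let $f_0\in H_{k_0}$ be non-ordinary with $L(\frac12,g\times\sym^2f_0)\neq0$. There are an integer $m$ and a finite set $\Sigma$ of primes different from $p$ with the following property. If $f\in H_k$ is non-ordinary, of any weight $k$, and
\[
\ell^{1-k/2}a_f(\ell)\ \equiv\ \ell^{1-k_0/2}a_{f_0}(\ell)\pmod{p^m\overline\Z_p}\qquad\text{for all }\ell\in\Sigma,
\]
then $L(\frac12,g\times\sym^2f)\ne0$.
\end{thm}

In the odd case we obtain the Selmer group counterpart of the prediction. Write $\ad_f$ for the trace zero adjoint of the $p$-adic Galois representation of $f$.

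\begin{thm}\label{thm:odd}
Let $E/\Q$ be an elliptic curve of analytic rank zero, with split multiplicative reduction at a prime $p\le5$. For all but $O_E(1)$ of the $f\in H_k$, the Bloch--Kato Selmer group $H^1_{\rm f}(\Q,V_pE\otimes\ad_f)$ has dimension one.
\end{thm}

Apart from the sign, \eqref{eq:H} holds for every elliptic curve with two primes of split multiplicative reduction, and hence for almost all curves ordered by height. An example with $\theta=1$ is $y^2+y=x^3+x^2-10x+10$. It has conductor $3\cdot41$, split reduction at both primes, and therefore sign $-1$.

For the family of \cite{DM}, Luo and Sarnak \cite{LS} computed the first moment on average over $k\le X$. With the convexity bound, such a formula gives about $X^{1-\epsilon}$ non-zero values among $X^2$ forms. To get a positive proportion by mollification, as Khan \cite{Kh} did for $\sym^2f$ alone, one would need a twisted second moment of the strength that gives subconvexity. In degree two, proportions tending to one have recently been obtained from modular forms modulo $2$ \cite{Pre}. Our central values are interpolated $p$-adically along Hida and Coleman families \cite{GS,Hs}, but such a family contains only boundedly many forms of each weight. Loeffler \cite{Lo} constructed $p$-adic $L$-functions on whole deformation spaces, in the range where an ordinary factor has dominant weight. Here the weight of $g$ stays equal to $2$. We know of no positive proportion result in the literature for $\FD_{g\times\sym^2H_k}$.

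The role of the split prime is easiest to see for Selmer groups. The Bloch--Kato condition at $p$ normally depends on the Hodge filtration of $f$, which need not vary continuously with the Hecke eigenvalues. For a Tate curve tensored with an adjoint representation, an exceptional zero of the kind found in \cite{MTT} removes this dependence (Lemma \ref{lem:BK}). A different rigidity of local conditions, in rank two, appears in \cite{BKNO}. We prove an automorphic version: the Steinberg representation occurs exactly once in the completed tensor square of the $p$-adic Banach representation attached to $f$ (Proposition \ref{prop:one}). This lets us interpolate a period of $f$ over the whole Hecke algebra. We then count eigenforms on closed subsets by the method of Marshall \cite{Ma} and Fu \cite{Fu}.

All results are unconditional. In \S\ref{sec:prelim} we collect the facts about $p$-adic representations that we need, and prove the counting formulas. Theorems \ref{thm:main} and \ref{thm:rigid} are proved in \S\ref{sec:even}, and Theorem \ref{thm:odd} in \S\ref{sec:odd}. In \S\ref{sec:concl} we say what remains open. The signs are computed in Appendix \ref{sec:app}.

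\section{Preliminaries}\label{sec:prelim}

Let $\KK$ be a large finite extension of $\Q_p$ containing the coefficients of $g$, with integers $\OO$, uniformizer $\varpi$ and residue field $\F$. When discussing a single eigenform we extend scalars further without comment. We write $\kappa$ for the cyclotomic character and $\omega$ for its reduction or Teichm\"uller lift. The dual of a Banach representation means the compact $\OO$-dual of its unit ball.

\subsection{Cusp Forms}\label{sec:cusp}

Let $\XX$ be the set of automorphic representations $\pi=\pi_f\otimes\eta$ of $\PGL_2(\A)$, where $f$ is a non-ordinary form in some $H_k$ and $\eta$ is a Dirichlet character of $p$-power conductor with $\eta^2=1$. The twist does not change $\sym^2f$, and we put $L(\pi)=L(\frac12,g\times\sym^2f)$. For primes $\ell\ne p$ let
\[
t_\ell(\pi)\ =\ \eta(\ell)\,\ell^{1-k/2}a_f(\ell).
\]
These are the Frobenius traces of a two-dimensional Galois representation $\rho_\pi$ with determinant $\kappa$. It is unramified outside $p$. Its restriction to the decomposition group at $p$ is absolutely irreducible, since $f$ is not ordinary. The two Satake parameters of $f$ at $p$ are distinct \cite[\S4]{CE}.

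Let $\TT$ be the closure of the $\OO$-algebra generated by the $t_\ell$ in $\prod_{\pi\in\XX}\overline\Z_p$. We view its elements as functions on $\XX$. There are finitely many residual representations, so $\TT$ is a quotient of a finite product of pseudodeformation rings \cite{Ch}. It is therefore a finite product of complete Noetherian local rings, whose residue fields we may take to be $\F$.

\subsection{Representations of $\PGL_2(\Q_p)$}\label{sec:reps}

Let $G=\PGL_2(\Q_p)$ and $K=\PGL_2(\Z_p)$, let $I\subset K$ be the Iwahori subgroup, and put $w=\mat01p0$. The tree of $G$ has vertices $G/K$ and oriented edges $G/I$, and $w$ reverses the base edge $e_0$. Let $W_k={\rm Sym}^{k-2}\otimes\det^{1-k/2}$, which is self-dual. We use three groups of known results.

\medskip
\noindent\textbf{(R1)} (Barthel--Livn\'e \cite{BL}, Breuil \cite{Br}.) An irreducible $\F$-representation $\sigma$ of $K$ is, up to twist, the space of binary forms of some degree $r\le p-1$. Its compact induction is a sum $\bigoplus_x\sigma_x$ over the vertices. The Hecke operator $T$ is a sum of maps $T_{yx}:\sigma_x\to\sigma_y$ over adjacent vertices. The kernel of $T_{yx}$ consists of the forms vanishing at the point of $\mathbb P^1(\F_p)$ given by $y$. Put $\tau(\sigma,\lambda)={\rm coker}(T-\lambda)$. The absolutely irreducible smooth admissible representations of $G$ are:
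\begin{itemize}
\item the supersingular representations $\tau(\sigma,0)$;
\item the irreducible principal series, which have the form $\tau(\sigma,\lambda)$ with $\lambda\neq0$;
\item the characters, and the twists of the Steinberg representation $\St$.
\end{itemize}
If $\lambda\ne0$ and $\tau(\sigma,\lambda)$ is reducible, its constituents are one character and one twist of $\St$. The same holds for a reducible principal series. Summing over vertices gives an exact sequence $0\to\St\to\tau(\mathbf1,1)\to\mathbf1\to0$.

\medskip
\noindent\textbf{(R2)} (Berger--Breuil \cite{BB}, Colmez \cite{Co}, Colmez--Dospinescu--Pa\v sk\=unas \cite[\S1]{CDP}.) For $\pi\in\XX$ of weight $k$, the universal unitary completion $\Pi_\pi$ of $\pi_p\otimes W_k$ is an absolutely irreducible admissible Banach representation. It corresponds to the restriction of $\rho_\pi$ at $p$. Its reduction modulo $\varpi$ is either supersingular or has the constituents of a sum of two principal series.

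\medskip
\noindent\textbf{(R3)} (Pa\v sk\=unas \cite{Pa}; for all $p$, Pa\v sk\=unas--Tung \cite[Theorems 1.2, 1.3 and \S6]{PT}.) The category of duals of locally admissible $\OO$-torsion representations of $G$ is a product of blocks. Let $\BB$ be the finite set of blocks in which the $\Pi_\pi$ lie, and $P$ a projective generator for them. Each block belongs to a residual representation of $\Gal(\overline\Q_p/\Q_p)$, and has no supersingular member if that representation is reducible. Let $R$ be the product of the corresponding pseudodeformation rings with determinant $\kappa$. Then $R$ acts functorially on every object in these blocks, and it acts on $\Pi_\pi$ through $\tr\rho_\pi$. The ring ${\rm End}(P)$ is finite over $R$, so $P$ modulo the radical of $R$ has finite length. A Banach representation of finite length on which $R$ acts through $\tr\rho_\pi$ is a direct sum of copies of $\Pi_\pi$.

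\medskip
Restricting traces to the decomposition group gives a homomorphism $R\to\TT$. We also need (R3) in two variables.

\begin{lem}\label{lem:two}
Let $C$ be an admissible unitary Banach representation of $G\times G$, with unit ball $C^\circ$, which lies in $\BB$ for each factor. Let $\mathfrak r$ be the radical of $R\wt R$.

{\rm(i)} The $\mathfrak r$-torsion of $C^\circ/\varpi$ embeds in a finite successive extension of representations $\tau_1\boxtimes\tau_2$ with $\tau_i$ absolutely irreducible.

{\rm(ii)} The subspace of $C$ on which both copies of $R$ act through $\tr\rho_\pi$ embeds in a finite direct sum of copies of $\Pi_\pi\wt\Pi_\pi$.
\end{lem}

\begin{proof}
The functor $\Hom_{G\times G}(P\wt P,-)=\Hom_G(P,\Hom_G(P,-))$ is exact and kills no non-zero object (compare \cite[Appendix B]{GN}). The dual of $C$ is Noetherian over $\OO[[K\times K]]$, so it is a quotient of some $(P\wt P)^n$. Reducing modulo $\mathfrak r$ gives (i). For (ii), specialize both copies of $R$ at $\tr\rho_\pi$. By (R3), the Banach representation dual to $P\otimes_R\OO$ is a finite sum of copies of $\Pi_\pi$.
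\end{proof}

\subsection{Counting Formulas}\label{sec:count}

Let $\Gamma$ be the principal congruence subgroup of level $p^2$ in $\SL_2(\Z_p)$, viewed as an open normal subgroup of $K$. A module is called \emph{torsion} if it is torsion over the domain $\OO[[\Gamma]]$. For odd $p$ the next lemma is contained in Fu's work \cite[Theorem 1.4]{Fu}, and its first step is a case of a theorem of Ardakov and Wadsley \cite{AW}. We give a direct proof which includes $p=2$.

\begin{lem}\label{lem:fu}
If $M$ is a finitely generated torsion $\OO[[\Gamma]]$-module, then $\dim\Hom_{\OO[[\Gamma]]}(M,W_k)$ is bounded independently of $k$.
\end{lem}

\begin{proof}
It suffices to bound the kernel of a non-zero measure $\mu\in\OO[[\Gamma]]$ on $W_k$. Realize $W_k$ as polynomials of degree at most $n=k-2$, on which $\gamma=\mat abcd$ acts by $Q\mapsto(bz+d)^nQ(\gamma z)$ with $\gamma z=\frac{az+c}{bz+d}$. By Taylor's formula,
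\[
\mu Q\ =\ \sum_{i\ge0}A_i(z,n)\,Q^{(i)},\qquad A_i(z,n)\ =\ \int_\Gamma(bz+d)^n\,\frac{(\gamma z-z)^i}{i!}\,{\rm d}\mu(\gamma).
\]
The coefficient $A_i$ lies in $p^i\OO\langle z\rangle$, and is defined and continuous for all $n\in\Z_p$.

For no $n\in\Z_p$ do all the $A_i$ vanish. Otherwise take $z_0\in\overline\Z_p$ of degree at least $3$ over $\Q_p$. Then $\mu$ kills the function $(bz_0+d)^nQ(\gamma z_0)$ of $\gamma$, for every polynomial $Q$. The map $\gamma\mapsto\gamma z_0$ is injective, so by the $p$-adic Stone--Weierstrass theorem these functions are dense among continuous functions on $\Gamma$. This would force $\mu=0$.

Let $d(n)$ be the largest index $i$ for which the Gauss norm of $A_i$ is maximal. It is locally constant on $\Z_p$, hence bounded. Fix $n=k-2$ and scale $\mu$ so that the maximal norm is $1$. Let $Q_1,\dots,Q_m$ be linearly independent elements of the kernel, and put $Y=(Q_1,\dots,Q_m)$. Let $\Omega$ be the span of all derivatives of $Y$ over the completion of $\OO[z]_{(\varpi)}$. By the Wronskian criterion $\Omega$ has rank $m$. Differentiating $\sum A_iY^{(i)}=0$ a total of $r$ times expresses $Y^{(d(n)+r)}$ through lower derivatives modulo $\varpi\Omega$. So $\Omega/\varpi\Omega$ is spanned by $d(n)$ elements, and $m\le d(n)$.
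\end{proof}

We apply this to Emerton's completed cohomology $\widetilde H^1$ of the modular curves of tame level one \cite{Em}. It is an admissible unitary Banach representation of $\GL_2(\Q_p)$. It contains two copies of $\pi_p\otimes W_k$ for each $\pi\in\XX$ of weight $k$, and $\Hom_{\GL_2(\Z_p)}(W_k,\widetilde H^1)=H^1(\SL_2(\Z),W_k)$. Let $C_1$ be the closure of the sum of all these copies, and let $M$ be its dual.

The closure of the Hecke algebra in ${\rm End}(C_1)$, for pointwise convergence, is compact and embeds in $\prod_\XX\overline\Z_p$. So it equals $\TT$. The action of $R$ on $C_1$ factors through $R\to\TT$, because it does so on a dense subspace. As $M$ is a quotient of some $P^n$, it follows that $M/\mm M$ has finite length for each maximal ideal $\mm$ of $\TT$.

\begin{prop}\label{prop:count}
Let $J$ be an ideal of $\TT$, and let $n_k(J)$ be the number of non-ordinary $f\in H_k$ such that $J$ vanishes at $\pi_f$. Then $n_k(J)=\theta_J|H_k|+O_J(1)$ for a rational number $\theta_J$.
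\end{prop}

\begin{proof}
Put $\Lambda=\OO[[K]]$ and $M_J=M/JM$. By the Eichler--Shimura isomorphism,
\[
\dim\Hom_\Lambda(M_J,W_k)\ =\ \dim\Hom_K(W_k,C_1[J])\ =\ 2n_k(J)+O(1),
\]
where the error allows for ordinary forms and Eisenstein series. The group $K$ has no non-trivial finite normal subgroup. So $\F[[K]]$ is a prime ring \cite[Theorem A]{AB}, and hence so is $\Lambda$. Inverting the non-zero elements of $\OO[[\Gamma]]$ therefore turns $\Lambda$ into a simple Artinian ring. Over it some power $M_J^a$ with $a\geq1$ becomes free, say of rank $b$. Clearing denominators gives $\Lambda$-linear maps $M_J^a\to\Lambda^b$ and $\Lambda^b\to M_J^a$ with torsion cokernels. By Lemma \ref{lem:fu}, $a\dim\Hom_\Lambda(M_J,W_k)=b(k-1)+O(1)$.
\end{proof}

For $p\le5$ every $\rho_\pi$ is residually of the form $\omega^i\oplus\omega^{1-i}$ \cite{Se}. Thus each non-ordinary $f$ has a twist in the subset $\XX_0\subset\XX$ where the residual representation is $1\oplus\omega$. Let $A=\OO[[x,y]]$.

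\begin{prop}\label{prop:small}
Let $p\le5$. There is a continuous representation $\rho:\Gal(\overline\Q/\Q)\to\GL_2(A)$, unramified outside $p$ and of determinant $\kappa$, with these properties.

{\rm(i)} For each $\pi\in\XX_0$, $\rho_\pi$ is the specialization of $\rho$ at a point $z_\pi$ of the open unit bidisc.

{\rm(ii)} Modulo $y$, $\rho$ is triangular with diagonal characters $\psi$ and $\kappa\psi^{-1}$, where $\psi$ is the universal character of the cyclotomic $\Z_p$-extension.

{\rm(iii)} If $\delta\in A$ is non-zero, then $\delta(z_\pi)=0$ for only $O_\delta(1)$ of the $\pi\in\XX_0$ of weight $k$.
\end{prop}

\begin{proof}
We use explicit generators, as in \cite{Bo}. Every $\rho_\pi$ with $\pi\in\XX_0$ factors through the Galois group $\mathcal G$ over $\Q$ of the maximal pro-$p$ extension of $\Q(\mu_p)$ unramified outside $p$ and $\infty$. Put $a=1+x$.

Let $p=2$. The Frattini quotient of $\mathcal G$ is $\Gal(\Q(\mu_8)/\Q)$. So $\mathcal G$ is generated by a complex conjugation $c$ and an element $\gamma$ with $\kappa(\gamma)=5$. Set
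\[
\rho(c)=\mat110{-1},\qquad \rho(\gamma)=\mat a0y{5/a}.
\]
Once determinants are fixed, the trace of any word in two $2\times2$ matrices is a polynomial in their traces and the trace of their product. Here the variable traces are $u=a+5/a$ and $v=a+y-5/a$. Any values of $u,v$ in the open unit disc come from a point $(x,y)$ of the bidisc, so each $\rho_\pi$ is a specialization. Put $A_0=\OO[[u,v]]$; then $A$ is finite over $A_0$.

Let $p=3$ or $5$. Then $\mathcal G=\mathcal G_1\rtimes\Delta$, with $\mathcal G_1$ pro-$p$ and $\Delta=\F_p^\times$. Since $\Q(\mu_p)$ has class number one, Kummer theory shows that the Frattini quotient of $\mathcal G_1$ is $1\oplus\omega$ for $p=3$ and $1\oplus\omega\oplus\omega^{-1}$ for $p=5$. By \cite[\S2]{Bo} there are generators $\gamma$, $\beta$ and (for $p=5$) $\beta'$, which conjugation by $\Delta$ raises to the powers $1$, $\omega$ and $\omega^{-1}$. Set $\rho|_\Delta={\rm diag}(1,\omega)$, $\rho(\gamma)={\rm diag}(a,\kappa(\gamma)/a)$, and
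\[
\rho(\beta)=\mat{1+y}1{2y+y^2}{1+y}\quad(p=3),\qquad\quad \rho(\beta)=\mat10y1,\ \ \rho(\beta')=\mat1101\quad(p=5).
\]
The conjugation relations force each irreducible $\rho_\pi$ to take this form in a suitable eigenbasis of $\Delta$. (For $p=5$ they first show that $\rho_\pi(\beta)$ and $\rho_\pi(\beta')$ are unipotent.) Both $x$ and $y$ are linear combinations of traces. Put $A_0=A$.

In all cases we have points $z_\pi$, and a surjection of $A_0$ onto the local factor $\TT_\mm$ belonging to $\XX_0$. So far $\rho$ is only a representation of the free pro-$p$ group on our generators, extended by $\Delta$. Once (iii) is proved, the points $z_\pi$ are Zariski dense, so $\rho$ satisfies the relations of $\mathcal G$. Then (i) and (ii) are clear.

To prove (iii), take a norm and divide by a power of $\varpi$, so that $\delta\in A_0$ and $\varpi\nmid\delta$. By Lemma \ref{lem:fu} it suffices to show that $M_\mm/\delta M_\mm$ is torsion. We use a growth argument of the kind found in \cite[Appendix A]{GN}. Let $V=M_\mm/(\varpi,\delta)M_\mm$, and let $\nn$ be the maximal ideal of $\F[[\Gamma]]$. Choose $t$ in the maximal ideal of $A_0$ with $A_0/(\varpi,\delta,t)$ finite.

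The module $V/tV$ has finite length, and by (R3) its constituents are dual to subquotients of principal series. The $\Gamma^{p^n}$-invariants of such a subquotient have dimension $O(p^n)$. Indeed $\Gamma^{p^n}$ has $O(p^n)$ orbits on $\mathbb P^1(\Q_p)$, and $H^1(\Gamma^{p^n},\F)$ has dimension $3$. As $\gamma^{p^n}-1\in\nn^{p^n}$ for $\gamma\in\Gamma$, we get $\dim V/(t,\nn^j)V=O(j)$. Also $t^eV\subset\nn V$ for some $e$, so $t^{ej}$ kills $V/\nn^jV$. Hence
\begin{equation}\label{eq:growth}
\dim V/\nn^jV\ =\ O(j^2).
\end{equation}
If $M_\mm/\delta M_\mm$ were not torsion, it would have a map to $\OO[[\Gamma]]$ which is non-zero modulo $\varpi$. Then $V$ would map onto a non-zero left ideal of $\F[[\Gamma]]$. The graded ring of $\F[[\Gamma]]$ is a polynomial ring in three variables, so this would give $\dim V/\nn^jV\gg j^3$, contradicting \eqref{eq:growth}.
\end{proof}

\section{$\FD_{g\times\sym^2H_k}$ with Even Sign}\label{sec:even}

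Throughout this section we assume \eqref{eq:H}. In particular the local component of $g$ at $p$ is $\St$. In \S\ref{sec:period} we detect $L(\pi)$ by the period of one special vector. In \S\ref{sec:local} we characterize that vector without reference to the weight, and in \S\ref{sec:interp} we deduce that non-vanishing is an open condition. In \S\ref{sec:jacobi} we show that this open set is large enough.

\subsection{Central Values and Periods}\label{sec:period}

Choose a prime $q\ne p$ dividing $N$ to an odd power. Let $F$ be a real quadratic field in which $q$ is inert and all other primes dividing $N$ split. The sign of $g\otimes\chi_F$ is $\varepsilon(g)\chi_F(-N)=1$, so by \cite{FH} we may choose $F$ with $L(\frac12,g\otimes\chi_F)\ne0$. Let $B$ be the quaternion algebra over $\Q$ ramified at $q$ and $\infty$. Then $B_F=B\otimes F$ is totally definite and split at all finite places.

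Since its conductor exponent at $q$ is odd, $g$ transfers to a representation $\pi_g^B$ of $B^\times$. For $\pi\in\XX$ the base change $\pi_F$ is cuspidal, and we let $\pi'$ be its transfer to $B_F^\times$. As in Ichino's work \cite{Ic1}, we reach the degree six $L$-function through the Asai factorization
\begin{equation}\label{eq:asai}
L(s,g\times{\rm As}\,\pi_F)\ =\ L(s,g\times\sym^2f)\,L(s,g\otimes\chi_F).
\end{equation}

We use Jacquet's conjecture on trilinear periods, proved in \cite{HK} for split cubic algebras and in \cite{PSP,Ic2} in general. It says that the left side of \eqref{eq:asai} is non-zero at $s=\frac12$ if and only if, for some quaternion algebra over $\Q$, both $g$ and $\pi_F$ transfer and the period between the transfers is non-zero. Such an algebra is split at the finite primes that split in $F$, where $\pi_F$ is principal series. It is also split at primes not dividing $N$. It is ramified at $\infty$, because the weights $(k,k,2)$ are balanced \cite{Pr}. So it must be $B$. Thus $L(\pi)\ne0$ if and only if
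\begin{equation}\label{eq:period}
\mathcal P(\Phi,\varphi)\ =\ \int_{B^\times\A^\times\backslash B^\times(\A)}\Phi(b)\,\varphi(b)\,{\rm d}b
\end{equation}
is not identically zero on $\pi'\otimes\pi_g^B$.

For any $G$-module $V$ put
\[
\cS(V)\ =\ \Big\{v\in V^I:\ wv=-v,\ \sum_{\gamma\in K/I}\gamma v=0\Big\}.
\]
These relations present $\St$, so $\cS(V)=\Hom_G(\St,V)$. The functor $\cS$ is left exact. On tensor products, and on representations of $G\times G$, we always apply it to the diagonal action.

Let $u\in\pi_p$ be the spherical vector, twisted by $\eta$ if necessary, and let $\iota\in W_k\otimes W_k$ be the invariant tensor. We define the \emph{Wronskian}
\[
\Wr_\pi\ =\ (u\otimes wu-wu\otimes u)\otimes\iota\ \in\ (\pi_p\otimes W_k)^{\otimes2}.
\]
The twist cancels in the tensor square, so to study it we may take $\eta=1$. The vectors $u$ and $wu$ are independent and fixed by $I$, and $\sum_{K/I}\gamma wu$ is a multiple of $u$. Hence $\Wr_\pi$ is a non-zero element of $\cS((\pi_p\otimes W_k)^{\otimes2})$.

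The components of $\pi'$ at $p$ and $\infty$ are $\pi_p\boxtimes\pi_p$ and $W_k\boxtimes W_k$. Let $\pi^{(p)}$ be the product of its other components. For $\xi\in\pi^{(p)}$ we may view $\Wr_\pi\otimes\xi$ as a vector of $\pi'$.

\begin{lem}\label{lem:test}
We have $L(\pi)\ne0$ if and only if $\mathcal P(\Wr_\pi\otimes\xi,\varphi)\ne0$ for some $\xi\in\pi^{(p)}$ and $\varphi\in\pi_g^B$.
\end{lem}

\begin{proof}
Invariant trilinear forms at $p$ and at $\infty$ are unique up to scalars \cite{Pr}, so $\mathcal P$ factors at these places. The form at $\infty$ is non-zero on $\iota$. At $p$, the vector $u\otimes wu-wu\otimes u$ generates a copy of $\St$ in the unitary representation $\pi_p\otimes\pi_p$. Project orthogonally onto this copy, which is admissible, and pair with $\St$. This gives an invariant trilinear form that does not kill the vector, and by uniqueness it is the local factor.
\end{proof}

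\subsection{Harmonic Cochains}\label{sec:local}

Let $V$ be a smooth $\OO$-torsion representation of $G$, or the unit ball of a Banach representation. Let $\HH(V)$ be the module of functions $c$ from oriented edges to $V$ such that:
\begin{itemize}
\item $c$ changes sign when an edge is reversed;
\item the values of $c$ on the edges leaving any vertex sum to zero;
\item the set $\{\gamma^{-1}c(\gamma e_0):\gamma\in G\}$ is relatively compact (finite, in the smooth case).
\end{itemize}
We give $\HH(V)$ the topology of pointwise convergence and the action $(\gamma c)(e)=\gamma c(\gamma^{-1}e)$. The functor $\HH$ is left exact.

Given $v\in\cS(V_1\wt V_2)$ and $\mu$ in the compact dual $V_1^\vee$, put $c_\mu(\gamma e_0)=(\mu\otimes1)(\gamma v)$. Then $c_\mu\in\HH(V_2)$, and $\mu\mapsto c_\mu$ is continuous and equivariant. The values $c_\mu(e_0)$ determine $v$, so
\begin{equation}\label{eq:slice}
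\cS(V_1\wt V_2)\ \hookrightarrow\ \Hom_G^{\rm cont}(V_1^\vee,\HH(V_2)).
\end{equation}

We measure representations of finite length by two additive functions $s$ and $s'$, whose values on absolutely irreducible representations are
\[
\begin{array}{c|cccc}
&\text{supersingular}&\text{principal series}&\text{twist of }\St&\text{character}\\\hline
s&2&1&1&0\\
s'&2&1&0&1
\end{array}
\]

\begin{lem}\label{lem:harm}
Let $\tau$ be a smooth representation of finite length with absolutely irreducible constituents. Then $\HH(\tau)$ is compact, its dual has finite length, and $s(\HH(\tau)^\vee)\le s'(\tau)$.
\end{lem}

\begin{proof}
\textbf{Case $\tau=\tau(\sigma,\lambda)$.} Let $\mathcal E$ be the kernel of $T-\lambda$ on $\prod_x\sigma_x$. It is dual to a representation $\tau(\sigma^\vee,\lambda')$, where $\lambda'=0$ exactly when $\lambda=0$. So $s(\mathcal E^\vee)=s'(\tau)$. For an edge $e$ from $x$ to $y$, let $Z_e$ be the half-tree cut off by $e$ that contains $x$. For $h\in\mathcal E$ put
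\[
c_h(e)\ =\ \text{the class in $\tau$ of }\ (T-\lambda)(1_{Z_e}h)\ =\ T_{yx}h_x-T_{xy}h_y.
\]
The sum over edges leaving $x$ is the class of $(T-\lambda)h_x$, which is zero. Thus $h\mapsto c_h$ is a continuous equivariant map $\mathcal E\to\HH(\tau)$. It suffices to show that it is onto.

Let $c\in\HH(\tau)$. By the finiteness condition there is an $r$ such that each $c(e)$ has a lift $\tilde c(e)\in\bigoplus_x\sigma_x$ supported within distance $r$ of $e$. Choose the lifts to change sign under reversal. For each vertex $x$,
\[
\sum_{e\text{ leaving }x}\tilde c(e)\ =\ (T-\lambda)b_x
\]
with $b_x$ of finite support. By (R1), any $p$ of the $p+1$ maps $T_{yx}$ out of a vertex are jointly injective. So $T-\lambda$ increases the radius of the support about $x$ by exactly one, and $b_x$ is supported within distance $r$ of $x$. The sum $h=\sum_xb_x$ is therefore locally finite. On summing over $x\in Z_e$ the interior edges cancel, leaving
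\[
\tilde c(e)\ =\ (T-\lambda)\sum_{x\in Z_e}b_x.
\]
Adding this to the same identity for the reversed edge shows that $h\in\mathcal E$. Finally $\sum_{x\in Z_e}b_x-1_{Z_e}h$ has finite support, so $c=c_h$.

\textbf{Case $\tau=\mathbf1$ or $\St$.} Scalar harmonic cochains form the dual of $\St$, which settles $\tau=\mathbf1$. Next, $\HH(\St)$ is the kernel of $\HH(\tau(\mathbf1,1))\to\HH(\mathbf1)$. This map sends $c_h$ to the cochain $h_x-h_y$. Its kernel comes from constant $h$, and so is finite. Twists by characters are treated in the same way.

\textbf{General case.} The module $\HH(\tau)$ is the union of the compact $G$-submodules $\HH(\tau,Y)$ on which $\gamma^{-1}c(\gamma e_0)$ lies in a given finite $I$-stable submodule $Y$. In the cases above it equals one of them. We carry this statement along in an induction on the length. Given $0\to\tau'\to\tau\to\tau''\to0$, the images of the $\HH(\tau,Y)$ in $\HH(\tau'')$ are closed $G$-submodules, so they stabilize. The kernel $\HH(\tau')$ lies in one $\HH(\tau,Y)$. Hence $\HH(\tau)=\HH(\tau,Y)$ for large $Y$, and the bound follows from left exactness.
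\end{proof}

\begin{prop}\label{prop:one}
{\rm(i)} If $\tau_1,\tau_2$ are absolutely irreducible, then $\cS(\tau_1\otimes\tau_2)$ is finite.

{\rm(ii)} For $\pi\in\XX$, the space $\cS(\Pi_\pi\wt\Pi_\pi)$ is the line spanned by $\Wr_\pi$.
\end{prop}

\begin{proof}
By \eqref{eq:slice}, the space in (i) embeds in $\Hom_G(\HH(\tau_2)^\vee,\tau_1)$, which is finite by Lemma \ref{lem:harm}.

For (ii) write $\Pi=\Pi_\pi$, with unit ball $\Pi^\circ$ and reduction $\overline\Pi$. By (R1) and (R2), $s(\overline\Pi)=s'(\overline\Pi)=2$. The module $\HH(\Pi^\circ)=\varprojlim\HH(\Pi^\circ/\varpi^n)$ is compact and has no $\varpi$-torsion, and its reduction embeds in $\HH(\overline\Pi)$. So it is the dual of an admissible Banach representation $\Pi^\dagger$ whose reduction has finite length and $s\le2$.

By \eqref{eq:slice}, $\cS(\Pi\wt\Pi)$ embeds in $\Hom_G(\Pi^\dagger,\Pi)$. Since $\Pi$ is absolutely irreducible, two independent maps would give a surjection $\Pi^\dagger\to\Pi\oplus\Pi$, forcing $s\ge4$. So the dimension is at most one, and $\Wr_\pi$ is a non-zero element.
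\end{proof}

\begin{rek}
The vector $\Wr_\pi$ is built from a spherical vector and an algebraic representation, and neither makes sense at a general point of the deformation space. Part (ii) describes the same line in terms that make sense everywhere.
\end{rek}

\subsection{Interpolation}\label{sec:interp}

Let $U$ be a compact open subgroup of $B_F^\times$ away from $p$ and $\infty$, contained in a fixed product of groups $\GL_2(\OO_{F,\mathfrak l})$. Consider the continuous $\KK$-valued functions on
\[
B_F^\times\,\backslash\,B_F^\times(\A_{F,{\rm fin}})\,/\,\A_{F,{\rm fin}}^\times U.
\]
Since $p$ splits in $F$, they form an admissible unitary Banach representation of $G\times G$. Let $C$ be the direct summand that lies in $\BB$ for each factor.

The locally $W_k\boxtimes W_k$-algebraic vectors are the classical forms of that weight \cite[\S3.2]{Em}. Explicitly, a classical form is a locally constant $B_F^\times$-equivariant map $\Psi$ with values in $W_k\boxtimes W_k$. Together with the tensor $\iota$, it gives the complex function $\langle b_\infty^{-1}\Psi(b),\iota\rangle$ and the $p$-adic function $\langle b_p^{-1}\Psi(b),\iota\rangle$. Because $\iota$ is invariant, these two functions agree on $B^\times(\A)$.

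The space $C$ carries an action of the commutative ring $\mathcal R=(R\wt R)[T_{\mathfrak l}]$. Here $\mathfrak l\nmid p$ runs over the unramified primes of $F$ at which $U$ is maximal. Base change defines a homomorphism $\mathcal R\to\TT$. It is the given map on each copy of $R$, and it sends $T_{\mathfrak l}$ to $t_\ell$ or $t_\ell^2-2\ell$ according as the prime $\ell$ below $\mathfrak l$ is split or inert. Each $\pi\in\XX$ thus gives a character of $\mathcal R$, with eigenspace $C[\pi]$.

\begin{lem}\label{lem:classical}
We have $\cS(C[\pi])=\Wr_\pi\otimes(\pi^{(p)})^U$. Its dimension $n_U$ does not depend on $\pi\in\XX$.
\end{lem}

\begin{proof}
The classical forms in $\pi'$ give the subspace $(\pi_p\otimes W_k)^{\boxtimes2}\otimes(\pi^{(p)})^U$. Any $G$-map from $\pi_p\otimes W_k$ to a unitary Banach representation extends to $\Pi_\pi$. So by (R3) this subspace lies in $C[\pi]$, which gives one inclusion.

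Conversely, by Lemma \ref{lem:two}(ii), $C[\pi]$ embeds equivariantly in a finite sum of copies of $\Pi_\pi\wt\Pi_\pi$. By Proposition \ref{prop:one}(ii), every element of $\cS(C[\pi])$ is therefore locally $W_k\boxtimes W_k$-algebraic for $G\times G$. It is thus classical, and it belongs to $\pi'$ by strong multiplicity one. Applying Proposition \ref{prop:one}(ii) once more gives the other inclusion.

Each local factor of $\pi^{(p)}$ is an irreducible unramified principal series. Its restriction to $\GL_2(\OO_{F,\mathfrak l})$ is the space of smooth functions on the projective line, whatever $\pi$ may be. So $n_U$ is constant.
\end{proof}

\begin{prop}\label{prop:open}
Let $\pi_0\in\XX$ with $L(\pi_0)\ne0$. There is an $h\in\TT$ with $h(\pi_0)\ne0$ such that $L(\pi)\ne0$ for every $\pi\in\XX$ with $h(\pi)\ne0$.
\end{prop}

\begin{proof}
Choose $\xi$ and $\varphi$ for $\pi_0$ as in Lemma \ref{lem:test}, and choose $U$ fixing $\xi$. By linearity we may assume that $\varphi$ has values in $\KK$.

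Let $\mathcal M$ be the compact $\OO$-dual of $\cS(C^\circ)$. It is an $\mathcal R$-module. The dual of $\mathcal M/\mathfrak r\mathcal M$ embeds in $\cS((C^\circ/\varpi)[\mathfrak r])$, which is finite by Lemma \ref{lem:two}(i) and Proposition \ref{prop:one}(i). By Nakayama's lemma, $\mathcal M$ is finitely generated over $R\wt R$. Hence $\mathcal M_\TT=\mathcal M\otimes_{\mathcal R}\TT$ is a finitely generated $\TT$-module. Its fiber at any $\pi\in\XX$ is dual to $\cS(C[\pi])$, and so has dimension $n_U$.

The restrictions to $B^\times$ of the elements $v\in\cS(C)$ are all fixed by one compact open subgroup. So $\mathcal P(v,\varphi)$ is given by a fixed finite sum. After scaling $\varphi$, it defines an element $\mu_1\in\mathcal M$. By Lemmas \ref{lem:test} and \ref{lem:classical}, $\mu_1$ is non-zero in the fiber at $\pi_0$, and $L(\pi)\neq0$ whenever $\mu_1$ is non-zero in the fiber at $\pi$.

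Choose $\mu_2,\dots,\mu_{n_U}\in\mathcal M_\TT$ completing $\mu_1$ to a basis of the fiber at $\pi_0$. By Nakayama's lemma there is an $h\in\TT$ with $h(\pi_0)\ne0$ and $h\mathcal M_\TT\subset\sum_i\TT\mu_i$. If $h(\pi)\ne0$, these $n_U$ elements span the $n_U$-dimensional fiber at $\pi$. In particular $\mu_1$ is non-zero there.
\end{proof}

\subsection{Jacobi Forms}\label{sec:jacobi}

We still need a supply of non-zero values. Since $\varepsilon(g)=-1$, the form $g$ corresponds to a Jacobi cusp form $\sum c(n,r)e(n\tau+rz)$ of weight $2$ and index $N$ \cite{SZ}. Its coefficients satisfy $c(n,-r)=c(n,r)$, and depend only on $r^2-4Nn$ and on $r$ modulo $2N$. By \cite[\S3]{EZ}, its Taylor expansion in $z$ gives for each even $k$ a cusp form $\Phi_k$ of weight $k$ and level one. Its $n$th coefficient is
\begin{equation}\label{eq:taylor}
b_k(n)\ =\ \sum_{\alpha\overline\alpha=Nn}c(n,\alpha+\overline\alpha)\,\frac{\alpha^{k-1}}{\alpha-\overline\alpha},
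\end{equation}
where $\alpha$ runs over all imaginary quadratic integers of norm $Nn$.

The representation generated by the Jacobi form is the product of a Weil representation and a metaplectic representation whose Waldspurger lift is $g$ \cite[Chapter 7]{BS}. So $\langle f,\Phi_k\rangle$ is an $\SL_2$-period of $f$ against this product. By Qiu's formula \cite[Theorem 4.5]{Qi}, which extends \cite{Ic1}, the square of the absolute value of such a period is a multiple of $L(\frac12,g\times\sym^2f)$. Thus
\begin{equation}\label{eq:qiu}
\langle f,\Phi_k\rangle\ne0\quad\Longrightarrow\quad L(\tfrac12,g\times\sym^2f)\ne0.
\end{equation}

\begin{lem}\label{lem:unbounded}
The number of $f\in H_k$ with $L(\frac12,g\times\sym^2f)\ne0$ is unbounded as $k$ varies.
\end{lem}

\begin{proof}
Fix $d$. By \eqref{eq:qiu} it suffices to find a $k$ for which the Hecke translates of $\Phi_k$ span a space of dimension at least $d$.

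If $D=r^2-4Nn$ is a negative fundamental discriminant prime to $N$, then $|c(n,r)|^2$ is a non-zero multiple of $L(\frac12,g\otimes\chi_D)$ \cite[\S II.4]{GKZ}. By \cite{FH} it is non-zero for infinitely many $D$. Choose such $D_1,\dots,D_d$ for which the fields $K_i=\Q(\sqrt{D_i})$ are linearly disjoint. Choose $2d$ distinct primes $\ell_i,m_i\nmid2N$ such that $\ell_i$ and $m_i$ split in $K_i$ and are inert in $K_j$ for $j\ne i$. Moving $r_i$ within its class modulo $2N$, we can arrange that $\ell_i$ and $m_i$ each divide $r_i^2-D_i$ exactly once. Put
\[
\alpha_i=\tfrac12(r_i+\sqrt{D_i}),\qquad \alpha_i\overline\alpha_i=N\ell_in_i.
\]
No $\ell_i$ divides any $n_j$. So $b_k(\ell_in_j)$ is the $n_j$th coefficient of $T_{\ell_i}\Phi_k$, and it suffices to show that $\det(b_k(\ell_in_j))$ is not zero for all large even $k$.

By \eqref{eq:taylor}, this determinant is a linear combination of the sequences $(\beta_1\cdots\beta_d)^k$, where $\beta_i$ has norm $N\ell_in_{\nu(i)}$ for a permutation $\nu$. Suppose that $\prod\beta_i=\pm\prod\alpha_i$. Then $\beta_i$ and $\alpha_i$ have the same valuation at every place of $\overline\Q$ above $\ell_i$, since the other factors are units there. As a function of the place, this valuation has stabilizer $\Gal(\overline\Q/K_i)$. Hence $\beta_i\in K_i$. The prime $m_{\nu(i)}$ divides the norm of $\beta_i$ exactly once, so it is not inert in $K_i$. Therefore $\nu(i)=i$.

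The ratios $\beta_i/\alpha_i$ have norm $1$ and product $\pm1$. By linear disjointness they are rational, so $\beta_i=\pm\alpha_i$. For even $k$ these $2^d$ choices contribute equally. So $(\alpha_1\cdots\alpha_d)^k$ occurs with a non-zero coefficient. Distinct exponential sequences are linearly independent, and the determinant is non-zero for infinitely many even $k$.
\end{proof}

\subsection{Summary}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $J\subset\TT$ be the ideal of functions that vanish at every $\pi$ with $L(\pi)=0$. By Proposition \ref{prop:open}, $J$ vanishes at $\pi\in\XX$ exactly when $L(\pi)=0$. There are $O(1)$ ordinary forms in each weight, so Proposition \ref{prop:count} gives the formula with $\theta=1-\theta_J$. Lemma \ref{lem:unbounded} shows that $\theta\ne0$.

Let $p\le5$. As $\theta>0$, there is a $\pi_0\in\XX_0$ with $L(\pi_0)\ne0$. Take $h$ from Proposition \ref{prop:open}. Evaluation at the points $z_\pi$ maps $A$ onto a closed subring of $\prod_{\XX_0}\overline\Z_p$ which contains every $t_\ell$. So there is a $\delta\in A$ with $\delta(z_\pi)=h(\pi)$ for all $\pi\in\XX_0$, and $\delta\neq0$. By Proposition \ref{prop:small}(iii), $h$ vanishes at only boundedly many $\pi\in\XX_0$ of each weight. Every non-ordinary $f$ has a twist in $\XX_0$, so $\theta=1$.
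\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Take $h$ from Proposition \ref{prop:open} for $\pi_0=\pi_{f_0}$. Choose $\Sigma$ so that the $t_\ell$ with $\ell\in\Sigma$ separate the maximal ideals of $\TT$ and topologically generate the local factor containing $\pi_0$. On that factor, $h$ is a power series over $\OO$ in translates of these $t_\ell$. The stated congruences therefore give $h(\pi_f)\equiv h(\pi_0)\bmod p^m$. For large $m$ this is non-zero.
\end{proof}

\section{$\FD_{g\times\sym^2H_k}$ with Odd Sign}\label{sec:odd}

We now prove Theorem \ref{thm:odd}. Here the interpolation takes place in Galois cohomology, and we only need Proposition \ref{prop:small}. Put $V=V_pE$. By Tate's uniformization, for any Galois representation $\ad$ there is an exact sequence at $p$
\begin{equation}\label{eq:tate}
0\ \to\ \ad(1)\ \to\ V\otimes\ad\ \to\ \ad\ \to\ 0.
\end{equation}

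\subsection{The Local Condition}

\begin{lem}\label{lem:BK}
For non-ordinary $f\in H_k$, the space $H^1_{\rm f}(\Q_p,V\otimes\ad_f)$ is the kernel of the map to $H^1(\Q_p,\ad_f)$.
\end{lem}

\begin{proof}
Write $\ad=\ad_f$. It is crystalline, with Hodge--Tate weights $0,\pm(k-1)$. Its Frobenius eigenvalues have absolute value $1$, and exactly one of them equals $1$. We have $H^0(\Q_p,\ad)=0$ by local irreducibility, and $H^0(\Q_p,\ad(1))=0$ by weights. So the kernel in question is $H^1(\Q_p,\ad(1))$, of dimension $3$.

By \cite[\S3]{BK},
\[
\dim H^1_{\rm e}(\Q_p,\ad)\ =\ \dim D_{\rm dR}(\ad)/{\rm Fil}^0-\dim D_{\rm cris}(\ad)^{\varphi=1}\ =\ 1-1\ =\ 0.
\]
By duality, all of $H^1(\Q_p,\ad(1))$ lies in $H^1_{\rm g}$. The representation $V\otimes\ad$ is its own Tate dual, and its crystalline Frobenius eigenvalues have absolute value $1/p$. So for it $H^1_{\rm g}=H^1_{\rm f}$. This space also has dimension $3$, and the lemma follows.
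\end{proof}

\subsection{The Reducible Locus}

Now let $\ad$ be the trace zero adjoint of the representation $\rho$ of Proposition \ref{prop:small}, taken over $A[1/p]$. Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside the bad primes of $E$. Nekov\'a\v r's Selmer complex \cite{Ne}
\[
\cC\ =\ {\rm Cone}\big(R\Gamma(G_S,V\otimes\ad)\to R\Gamma(\Q_p,\ad)\big)[-1]
\]
is perfect and commutes with specialization. At the specializations used below, $V\otimes\ad$ is pure of weight $-1$, so its local cohomology at primes $\ell\ne p$ vanishes. By Lemma \ref{lem:BK}, the fiber of $\cC$ at $z_\pi$ therefore has $H^1$ equal to $H^1_{\rm f}(\Q,V\otimes\ad_f)$.

Modulo $y$, the representation $\ad$ has a filtration with quotients $\chi$, $1$, $\chi^{-1}$, where $\chi=\psi^2\kappa^{-1}$. This filters $\cC$ by three complexes of Euler characteristic zero.

\textbf{The pieces $\chi^{\pm1}$.} The character $\chi$ specializes to infinitely many Dirichlet characters of $p$-power conductor. By Rohrlich \cite{Ro} we can choose a non-trivial one for which the twists of $E$ by $\chi^{\pm1}$ have non-zero central value. By Kato \cite[Corollary 14.3]{Ka} the corresponding Selmer groups vanish. These groups are the $H^1$ of our two pieces, whose $H^0$ and $H^3$ are zero. So both pieces are acyclic at this point, and hence at the generic point of $y=0$.

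\textbf{The trivial piece.} Since $E$ has analytic rank zero, $H^1_{\rm f}(\Q,V)=0$ by the same corollary. So $H^1$ of this piece is $H^0(\Q_p,\Q_p)$. Its cohomology is one-dimensional in degrees $1$ and $2$, and zero otherwise.

\subsection{Summary}

Over the discrete valuation ring $A_{(y)}$, the complex $\cC$ is thus represented by a single map $A_{(y)}\to A_{(y)}$ in degrees $1$ and $2$. The representation $V\otimes\ad$ is symplectic, and the submodule in \eqref{eq:tate} is Lagrangian. The local complexes at $\ell\neq p$ are acyclic over $A_{(y)}$, since they are so at the points just used. Hence the torsion of $H^2$ carries a non-degenerate skew-symmetric Cassels--Tate pairing (\cite{Fl}, \cite[\S10.2]{Ne}). As $2$ is invertible, a non-zero cyclic module has no such pairing. So the map is zero.

It follows that $H^1(\cC)$ has generic rank one. There is then a non-zero $\delta\in A$ such that the fiber of $\cC$ has one-dimensional $H^1$ wherever $\delta\ne0$. Proposition \ref{prop:small}(iii) completes the proof of Theorem \ref{thm:odd}. \qed

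\section{Conclusion}\label{sec:concl}

The second moment of the Satake parameters predicts orthogonal symmetry for $\FD_{g\times\sym^2H_k}$, and hence minimal vanishing at the central point for almost all $f$. Under \eqref{eq:H} with $p\le5$ we have confirmed this for the even families, with boundedly many exceptions in each weight. Consequently any finite set of such forms $g$ have simultaneously non-zero central values for all but boundedly many $f\in H_k$.

Several parts of the prediction remain open. For $p\ge7$ we expect $\theta=1$, but prove only $\theta>0$. What is missing is a non-zero central value on each irreducible component of the Hecke algebra. For the odd families we control Selmer groups, and not the derivative of the $L$-function. Our method also says nothing about zeros near, but not at, the central point.

Finally, both hypotheses on the fixed form are used in an essential way. The periods must be algebraic, which excludes the Maass form of \cite{DM}. The form must also be Steinberg at $p$, since this is what singles out the Wronskian.

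\appendix

\section{Gamma Factors and Signs}\label{sec:app}

For $n\ge1$ let $D_n$ be the two-dimensional representation of the real Weil group with $L$-factor $\Gamma_\C(s+\frac n2)$. Its root number is $i^{n+1}$ \cite{Kn}. The parameters of $g$ and $\sym^2f$ are $D_1$ and $D_{2k-2}\oplus{\rm sgn}$. Their tensor product is $D_{2k-1}\oplus D_{2k-3}\oplus D_1$, so
\[
L_\infty(s,g\times\sym^2f)\ =\ \Gamma_\C(s+k-\tfrac12)\,\Gamma_\C(s+k-\tfrac32)\,\Gamma_\C(s+\tfrac12).
\]
The archimedean root number is $i^{2k}\cdot i^{2k-2}\cdot i^2=1$.

At a finite prime $\ell$, the parameter of $\sym^2f$ is a sum of three unramified characters with product $1$. So the local root number is $\varepsilon_\ell(g)^3=\varepsilon_\ell(g)$, and the conductor is $N^3$. The analytic conductor therefore has size $N^3k^4$. Since $\varepsilon_\infty(g)=-1$,
\[
\varepsilon(g\times\sym^2f)\ =\ \prod_\ell\varepsilon_\ell(g)\ =\ -\varepsilon(g).
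\]

\end{document}
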